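# MINIMAL EXPONENTS OF THETA DIVISORS

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper concerns the margin by which the singularities of an irreducible theta divisor are better than rational. We prove three results. The first bounds the minimal exponent of a theta divisor from below, by a quantity that tends to the optimal value $2$ as the dimension grows; hyperelliptic Jacobians are the only exceptions. The second is a local inequality between the minimal exponent of a hypersurface and its first Hodge ideal. The third treats theta divisors that are both the sum and the difference of two subvarieties.

Let $(A,\Theta)$ be a principally polarized abelian variety (p.p.a.v.) of dimension $g\ge3$, with $\Theta$ symmetric. Kollár [Kol, 17.13] showed that the pair $(A,\Theta)$ is log canonical. Ein and Lazarsfeld [EL, Theorem 1] showed that if $(A,\Theta)$ is indecomposable, then $\Theta$ is normal with rational singularities. In terms of Saito's minimal exponent, these theorems read $\tilde\alpha(\Theta)\ge1$ and $\tilde\alpha(\Theta)>1$. The examples computed by Schnell and Yang [SY] do considerably better: the value is $3/2$ for a hyperelliptic Jacobian, $5/3$ for the intermediate Jacobian of a cubic threefold, and $2$ for the Jacobian of a general curve of genus at least four.

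**Theorem 1.** *Let $(A,\Theta)$ be an indecomposable p.p.a.v. of dimension $g\ge3$ which is not a hyperelliptic Jacobian. Then $\tilde\alpha_p(\Theta)\ge2$ at every point $p\in\Theta$, with at most one exception. An exceptional point $p_0$ is a two-torsion point, and*
$$\tilde\alpha_{p_0}(\Theta)\ \ge\ \frac{2g}{g+1},$$
*with equality if and only if $\operatorname{mult}_{p_0}\Theta=(g+1)/2$.*

The bound $2g/(g+1)$ is attained by cubic threefolds. The constant $2$ cannot be raised in any dimension $g\ge4$, since the theta divisor of a non-hyperelliptic Jacobian is singular in codimension four in $A$.

Write $\Sigma_k(\Theta)$ for the locus of points of multiplicity at least $k$.

**Corollary 2.** *Let $(A,\Theta)$ be a p.p.a.v. of dimension $g\ge3$.*

*(i) If $\tilde\alpha(\Theta)<2g/(g+1)$, then either $(A,\Theta)$ is a product and $\tilde\alpha(\Theta)=1$, or it is a hyperelliptic Jacobian and $\tilde\alpha(\Theta)=3/2$.*

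*(ii) If $(A,\Theta)$ is neither a product nor a hyperelliptic Jacobian, then for $k\ge2$ every component of $\Sigma_k(\Theta)$ has codimension at least $2k$ in $A$, except possibly for a single point when $g=2k-1$.*

The closest earlier work concerns the Hodge ideal $I_1(\Theta)$, whose zeroes are the points where $\tilde\alpha_p<2$. Mustaţă and Popa [MP1] proved a vanishing theorem for it, and used this to bound the multiplicities of isolated singularities. Meng and Popa [MeP], and independently Huang and Jiang [HJ], proved that its zero scheme is integral and is a summand of $\Theta$. Using work of Chen [Ch], they deduced that $\dim\operatorname{Sing}\Theta=g-3$ only for hyperelliptic Jacobians. Assuming the generic vanishing conjecture of [PP], the argument of [MeP] also shows that this scheme is at most a point in the non-hyperelliptic case, and gives Corollary 2(ii); see [CM, Question 4.7] and [SY] for the conjectures involved. Here that assumption is not needed.

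Knowing $I_1(\Theta)$ still leaves open how far below $2$ the exponent can fall. This is the main point of the paper, and it is settled by a local statement.

**Theorem 3.** *Let $D$ be a divisor with rational singularities on a smooth variety of dimension $n$, and suppose that $I_1(D)=\mathfrak m_p$ near a point $p$. Then*
$$\tilde\alpha_p(D)\ \ge\ \frac{2n}{n+1},$$
*with equality if and only if $\operatorname{mult}_pD=(n+1)/2$.*

The corresponding fact for multiplier ideals and log canonical thresholds is checked one divisor at a time on a resolution. The minimal exponent has no such formula, and we use complex powers instead. Let $f$ be an equation of $D$ and $z$ a general coordinate. By a theorem of Davis, Lőrincz and Yang [DLY], the distribution $|f|^{2s}|z|^{2b}$ has a line of poles through $(s,b)=(-\tilde\alpha_p,0)$. A resolution bounds the slope of this line from above, and the hypothesis on $I_1(D)$ turns out to bound it from below.

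To reduce Theorem 1 to Theorem 3, we use the symmetry of $I_1(\Theta)$ through the following result.

**Theorem 4.** *Let $X,V\subset A$ be subvarieties of positive dimension, with $\dim X+\dim V=g-1$ and*
$$X+V=\Theta=X-V.$$
*Then $\dim\operatorname{Sing}\Theta\ge g-3$.*

We do not classify the p.p.a.v.'s that carry an exceptional point, nor determine all the dimensions in which equality occurs in Theorem 1.

Theorem 3 is proved in §1 and Theorem 4 in §2; these two sections are independent. They are combined in §3, which ends with a variant for symmetric pluri-theta divisors.

## §0. Notation and Conventions

(0.1). All varieties are complex. Subvarieties are reduced and irreducible.

(0.2). If $f$ is a local equation at $p$ of a reduced divisor $D$ on a smooth variety, then $\tilde\alpha_p(D)$ is the negative of the largest root of $b_{f,p}(s)/(s+1)$, where $b_{f,p}$ is the Bernstein–Sato polynomial. It is $\infty$ at smooth points. We put $\tilde\alpha(D)=\min_p\tilde\alpha_p(D)$. The log canonical threshold of $D$ is $\min\{1,\tilde\alpha(D)\}$.

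(0.3). For an abelian variety $A$, we identify all its tangent spaces with $T=T_0A$, and its holomorphic one-forms with $T^*$.

## §1. Minimal Exponents and the First Hodge Ideal

We first collect the facts that will be used, and then prove Theorem 3.

*Review of Hodge Ideals and Complex Powers*

Let $X$ be a smooth affine variety of dimension $n$, and let $D=\operatorname{div}(f)$ be a reduced divisor on it.

**Theorem 1.1.**

(1.1.1) ([Sa1]). *$D$ has rational singularities if and only if $\tilde\alpha(D)>1$.*

(1.1.2) ([Sa2], [MP2]). *$I_1(D)$ is trivial at $p$ if and only if $\tilde\alpha_p(D)\ge2$.*

(1.1.3) ([MP2], [SY]). *If $D$ has multiplicity at least $k\ge2$ along a subvariety of codimension $c$ in $X$, then $\tilde\alpha_p(D)\le c/k$ at the points of that subvariety.*

(1.1.4) ([DLY]). *Suppose that $1<\tilde\alpha_p(D)<2$. Then on every sufficiently small ball about $p$, the meromorphic family of distributions $|f|^{2s}$ has a pole at $s=-\tilde\alpha_p(D)$.*

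The last statement is a special case of the theorem that the largest nontrivial pole of $|f|^{2s}$ is the negative of the minimal exponent.

We shall need the definition of $I_1(D)$ in explicit form. Suppose that $z_1,\dots,z_n$ are étale coordinates on $X$, and put
$$dv=dz_1\wedge\dots\wedge dz_n,\qquad \partial_\nu=\partial/\partial z_\nu,\qquad f_\nu=\partial_\nu f.$$
We let $\partial_\nu$ act on an $(n,0)$-form by differentiating its coefficient with respect to $dv$. Let $\pi:Y\to X$ be a log resolution of $D$ which is an isomorphism over $X\setminus D$, and set $E=(\pi^*D)_{\rm red}$. Consider the complex
$$\Omega_Y^{n-1}(\log E)\longrightarrow\omega_Y(E)\otimes\pi^*F_1\mathcal D_X,\qquad \eta\mapsto d\eta\otimes1+\sum_\nu(dz_\nu\wedge\eta)\otimes\partial_\nu,$$
placed in degrees $-1$ and $0$. By [MP1, §9], the image of its zeroth derived direct image in $\omega_X(*D)$ is $\omega_X(2D)\otimes I_1(D)$.

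In Čech terms this says the following. Fix a finite affine cover $\{U_i\}$ of $Y$. If $h\in I_1(D)$, then there are sections $\omega_i,\omega_i^\nu$ of $\omega_Y(E)$ on $U_i$, and a one-cocycle $(\eta_{ij})$ with values in $\Omega^{n-1}_Y(\log E)$, such that
$$\omega_i-\omega_j=d\eta_{ij},\qquad \omega_i^\nu-\omega_j^\nu=dz_\nu\wedge\eta_{ij},\qquad \frac{h\,dv}{f^2}=\omega_i-\sum_\nu\partial_\nu\omega_i^\nu. \tag{1.2}$$

Finally, let $k,\ell$ be integers. The family of distributions $|y|^{2\lambda}y^{-k}\bar y^{-\ell}$ on $\mathbf C$ continues meromorphically in $\lambda$, and
$$\text{its poles lie among the integers }\lambda\le k-1,\text{ whatever the value of }\ell. \tag{1.3}$$
Indeed, expand a test function in a Taylor series and use polar coordinates. The term $y^i\bar y^j$ contributes only if $i-k=j-\ell$, and then it gives a pole at $\lambda=k-1-i$. As in [At], we apply (1.3) one variable at a time in normal crossing charts.

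*Adding a Weight*

Assume now that $(X,D)$ is log canonical, so that $\pi^*(dv/f)$ is a section of $\omega_Y(E)$. Put $z=z_1$ and $H=\operatorname{div}(z)$. Assume that $H$ and $D$ have no common component, and that
$$E'=\big(\pi^*(D+H)\big)_{\rm red}$$
has simple normal crossings. For complex parameters $t$ and $b$, set
$$u=|f|^{2t}\,|z|^{2b}\,\bar f^{-2},\qquad \tau=t\,\frac{df}{f}+b\,\frac{dz}{z},$$
so that $\partial u=u\tau$ away from $D\cup H$.

Let $w$ be the product of $u$ with a rational $n$-form that has poles along $D+H$ and depends polynomially on $t,b$. For $\operatorname{Re}t,\operatorname{Re}b\gg0$ it defines a current on $X$, and this family of currents continues meromorphically to $\mathbf C^2$. We call $w$ *regular* if the continuation is holomorphic on the region $\operatorname{Re}t>0$, $\operatorname{Re}b>0$.

**Lemma 1.4.** *Let $\beta_i,\beta_i^\nu$ be sections of $\omega_Y(E')$ on $U_i$, depending polynomially on $t,b$. Let $\eta_{ij}$ be sections of $\Omega^{n-1}_Y(\log E')$ on $U_i\cap U_j$. Suppose that*
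$$\beta_i-\beta_j=d\eta_{ij}+\tau\wedge\eta_{ij},\qquad \beta_i^\nu-\beta_j^\nu=dz_\nu\wedge\eta_{ij}.$$
*Then $w=u\beta_i-\sum_\nu\partial_\nu(u\beta_i^\nu)$ is independent of $i$, and is regular.*

*Proof.* Both $u(\beta_i-\beta_j)$ and $\sum_\nu\partial_\nu\big(u(\beta_i^\nu-\beta_j^\nu)\big)$ equal $\partial(u\eta_{ij})$. This gives the first assertion.

Let $\psi$ be a test function on $X$, and let $\{\rho_i\}$ be a smooth partition of unity subordinate to the cover. When $\operatorname{Re}t$ and $\operatorname{Re}b$ are large, $u$ vanishes to high order along $E'$, so we may integrate by parts:
$$\int_X\psi\,w\wedge d\bar v=\sum_i\int_Yu\Big(\rho_i\psi\,\beta_i+\sum_\nu\partial_\nu(\rho_i\psi)\,\beta_i^\nu\Big)\wedge d\bar v .$$
The functions $\partial_\nu\psi$ are smooth on $Y$. The functions $\partial_\nu\rho_i$ may have poles, but $\sum_i\partial_\nu\rho_i=0$, and therefore
$$\sum_{i,\nu}(\partial_\nu\rho_i)\beta_i^\nu=\sum_{i,j,\nu}\rho_j(\partial_\nu\rho_i)(\beta_i^\nu-\beta_j^\nu)=\sum_{i,j}\rho_j\,\partial\rho_i\wedge\eta_{ij}.$$
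Thus the integral equals $\int_Yu\,\sigma$, where $\sigma$ is compactly supported and polynomial in $t,b$. In a chart where $E'=\{y_1\cdots y_r=0\}$, the form $\sigma$ is a smooth form divided by $y_1\cdots y_r$.

Let $N_m$ and $M_m$ be the orders of $f$ and $z$ along $y_m=0$. Up to a smooth factor that is entire in $(t,b)$, the integrand in this chart is
$$\prod_{m=1}^r|y_m|^{2(N_mt+M_mb)}\,y_m^{-1}\,\bar y_m^{-2N_m}.$$
If $\operatorname{Re}t>0$ and $\operatorname{Re}b>0$, then each $N_mt+M_mb$ has positive real part. By (1.3) with $k=1$, there are no poles in that region. ∎

Let $J\subset\mathcal O(X)$ be the ideal of functions $h$ for which the family of distributions
$$(s+1)\,h\,|f|^{2s}|z|^{2b}$$
is holomorphic on the region $\operatorname{Re}s>-2$, $\operatorname{Re}b>0$. Putting $s=t-2$, this means that $(1-t)\,u\,h\,dv/f^2$ is regular.

**Proposition 1.5.** $I_1(D)\subseteq J+(f_1)$.

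*Proof.* Let $k,\ell\in\mathcal O(X)$. Since $(X,D)$ is log canonical, Lemma 1.4 with $\eta_{ij}=0$ shows that the forms
$$u\,\frac{k}{f}\,dv\qquad\text{and}\qquad \partial_1\Big(u\,\frac{\ell}{f}\,dv\Big)=u\Big(\frac{\partial_1\ell}{f}+(t-1)\frac{\ell f_1}{f^2}+b\,\frac{\ell}{fz}\Big)dv \tag{1.5.1}$$
are regular.

Now let $h\in I_1(D)$, and choose data as in (1.2). Local vanishing [Laz, 9.4.1] gives
$$H^1(Y,\omega_Y(E))=H^1(Y,\omega_Y(E'))=0.$$
So there are sections $p_i$ of $\omega_Y(E)$ and $q_i$ of $\omega_Y(E')$ on $U_i$ with
$$p_i-p_j=\frac{df}{f}\wedge\eta_{ij},\qquad q_i-q_j=\frac{dz}{z}\wedge\eta_{ij}.$$
Apply Lemma 1.4 to $\beta_i=\omega_i+tp_i+bq_i$ and $\beta_i^\nu=\omega_i^\nu$. We find that
$$w=u\Big(\frac{h\,dv}{f^2}+tP+bQ\Big)$$
is regular, where
$$P=p_i-\sum_\nu\frac{f_\nu}{f}\,\omega_i^\nu,\qquad Q=q_i-\frac{\omega_i^1}{z}.$$

The forms $P$ and $Q$ do not depend on $i$. Their poles on $X$ can be read off outside a set of codimension two, where $\pi$ is an isomorphism. There $Q$ has at most simple poles along $D+H$, while
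$$P+\frac{h\,dv}{f^2}=p_i+\omega_i-\frac1f\sum_\nu\partial_\nu(f\omega_i^\nu)$$
has at most a simple pole along $D$. Hence there are $k,\ell\in\mathcal O(X)$ with
$$w=u\Big((1-t)\frac{h}{f^2}+t\,\frac{k}{f}+b\,\frac{\ell}{fz}\Big)dv.$$
Subtract the second form in (1.5.1), and then the regular form $u\,(tk-\partial_1\ell)\,dv/f$. What remains is
$$(1-t)\,u\,\frac{h+\ell f_1}{f^2}\,dv.$$
Therefore $h+\ell f_1\in J$. ∎

*Proof of Theorem 3.* Put $\alpha=\tilde\alpha_p(D)$. By (1.1.1) and (1.1.2), $1<\alpha<2$. In particular $D$ is normal and singular at $p$, so $n\ge3$. If the Hessian of $f$ at $p$ is nondegenerate, then $\alpha=n/2$. This forces $n=3$, and the theorem holds with equality. We assume from now on that the Hessian has a nonzero kernel.

Shrink $X$ so that there are coordinates generating the ideal $\mathfrak m_p$. Choose $\pi$ so that it resolves $\mathfrak m_p$ as well as $D$. For each component $E_m$ of $E$, let $a_m$ be its log discrepancy over $X$, and put
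$$N_m=\operatorname{ord}_{E_m}f,\qquad M_m=\operatorname{ord}_{E_m}\mathfrak m_p.$$
If $F$ is the exceptional divisor of $\operatorname{Bl}_pX$, then $a_m-nM_m$ is the log discrepancy of $E_m$ for the pair $(\operatorname{Bl}_pX,F)$. Since $F$ is smooth,
$$a_m\ge nM_m,\quad\text{with equality only if }E_m\text{ is the transform of }F. \tag{1.6}$$

Take for $z$ a general linear combination of the coordinates. By Bertini's theorem $E'$ has simple normal crossings, and $\operatorname{ord}_{E_m}z=M_m$ for all $m$. Moreover $dz$ is nonzero on the kernel of the Hessian. After a linear change of coordinates we may therefore suppose that $z=z_1$, and that $\partial_1$ lies in this kernel at $p$. Then $f_1\in\mathfrak m_p^2$.

In the local ring at $p$, Proposition 1.5 now gives $\mathfrak m_p\subseteq J+\mathfrak m_p^2$. By Nakayama's lemma, $z\in J_p$. Multiplying by $\bar z$ and shifting $b$, we conclude that on a small ball $U$ about $p$,
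$$(s+1)\,|f|^{2s}|z|^{2b}\ \text{ is holomorphic for }\operatorname{Re}s>-2,\ \operatorname{Re}b>1. \tag{1.7}$$

By (1.1.4) there is a test function $\psi$ on $U$ such that, writing
$$\zeta(s,b)=\int|f|^{2s}|z|^{2b}\,\psi\,dv\wedge d\bar v,$$
the function $\zeta(s,0)$ has a pole at $s=-\alpha$. Pull back to $Y$ and apply (1.3) with $k=\ell=0$. The polar divisor of $\zeta$ is then a union of lines from among
$$N_ms+M_mb+a_m+j=0\qquad\text{and}\qquad b+1+j=0\qquad(j=0,1,2,\dots).$$
One of the polar lines must pass through $(-\alpha,0)$, and it is necessarily of the first kind. For this line,
$$\alpha=\frac{a_m+j}{N_m}\ \ge\ n\,\frac{M_m}{N_m}$$
by (1.6). The line contains the points $(-\alpha-bM_m/N_m,\ b)$ for all real $b>1$. By (1.7), all of them have first coordinate at most $-2$. Letting $b$ decrease to $1$, we obtain
$$2\ \le\ \alpha+\frac{M_m}{N_m}\ \le\ \alpha+\frac{\alpha}{n},$$
which is the required inequality.

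If equality holds, then $j=0$ and $a_m=nM_m$. So $E_m$ is the transform of $F$ and $\alpha=n/\operatorname{mult}_pD$, whence $\operatorname{mult}_pD=(n+1)/2$. The converse follows from (1.1.3). ∎

## §2. Sums and Differences of Subvarieties

In this section we prove Theorem 4. The Gauss map of $\Theta$ takes the same value at $x+v$ and at $x-v$, and the idea is to study the ratio of the two gradients. As in [GS, Proposition 9], though for a different incidence locus, we detect components that dominate both factors of a product by integrating holomorphic forms.

*Proof of Theorem 4.* Suppose that $\dim\operatorname{Sing}\Theta\le g-4$. Put $d=\dim X$ and $L=\mathcal O_A(\Theta)$. Let $\tilde X\to X$ be a resolution, let $V^\circ$ be the smooth locus of $V$, and consider
$$m_\pm:\tilde X\times V^\circ\longrightarrow\Theta,\qquad (x,v)\mapsto x\pm v.$$
Both maps are dominant and generically finite. So for general $(x,v)$, the tangent hyperplanes to $\Theta$ at $x+v$ and at $x-v$ both equal $T_xX\oplus T_vV$.

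Let $\theta$ be an equation of $\Theta$. Then $d\theta$ is a section of $T^*\otimes L|_\Theta$ that vanishes exactly on $\operatorname{Sing}\Theta$. By what we have just seen,
$$m_+^*d\theta=\rho\cdot m_-^*d\theta, \tag{2.1}$$
as $T^*$-valued sections, for a nonzero rational section $\rho$ of the line bundle $\mathcal M=m_+^*L\otimes m_-^*L^{-1}$.

Let $R$ be the union of those components of $\operatorname{div}\rho$ that dominate both $\tilde X$ and $V^\circ$. By (2.1), each component of $R$ is mapped into $\operatorname{Sing}\Theta$ by $m_+$ or by $m_-$. It has dimension $g-2$, so the differential of that map has a kernel of dimension at least two along it. At its general point $(x,v)$, the map $\tilde X\to X$ is an isomorphism near $x$. Consequently
$$\dim\,(T_xX\cap T_vV)\ge2\quad\text{at the general point of each component of }R. \tag{2.2}$$

Let $\langle\,,\rangle$ be the positive definite hermitian form on $T$ given by the polarization. We claim that the tangent spaces of $X$ are not all orthogonal to those of $V$. Otherwise the abelian subvarieties $B$ and $B'$ generated by $X-X$ and $V-V$ would be orthogonal, so that $\dim B+\dim B'\le g$. Then $X$ would be a translate of $B$, or $V$ a translate of $B'$. In either case $\Theta$ would be invariant under a nonzero abelian subvariety, contrary to its ampleness.

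We may therefore fix a general point $v\in V^\circ$, and a vector $\xi\in T_vV$ such that the one-form $\lambda_1=\langle\,\cdot\,,\xi\rangle$ is nonzero on $X$. Let $W\subset T^*$ be the annihilator of $T_vV$. For general $x$, the forms in $W$ span $T_x^*X$. Hence we can choose $\lambda_2,\dots,\lambda_d\in W$ so that
$$\Omega=\lambda_1\wedge\lambda_2\wedge\dots\wedge\lambda_d\ne0\quad\text{in }H^0(\tilde X,\omega_{\tilde X}).$$

Since $v$ is general, $R$ cuts out a reduced divisor $\Delta$ on $\tilde X\times\{v\}$, and (2.2) holds at the general points of $\Delta$. At such a point, $W$ restricts to a subspace of $T_x^*X$ of dimension at most $d-2$. Thus
$$\Omega\text{ vanishes along }\Delta. \tag{2.3}$$
(When $d=1$, (2.2) says that $\Delta$ is empty.)

Trivialize $\mathcal M$ on open sets covering $\tilde X\times\{v\}$, and let $\rho_i$ be the corresponding local expressions for $\rho$. Differentiating in the direction $\xi$ of the second factor gives meromorphic functions
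$$h_i=\big(\partial_\xi\rho_i/\rho_i\big)\big|_{\tilde X\times\{v\}}.$$
A component of $\operatorname{div}\rho$ outside $R$ either misses $\tilde X\times\{v\}$ or is pulled back from $\tilde X$. In neither case does it contribute a pole. So the $h_i$ have at most simple poles along $\Delta$, and by (2.3) the forms $h_i\Omega$ are holomorphic.

On the other hand, the cocycle $h_i-h_j$ represents the derivative in the direction $\xi$ of the family of line bundles $\mathcal M|_{\tilde X\times\{v\}}$. These are the pullbacks of $t_{2v}^*L\otimes L^{-1}$, so this derivative is a nonzero multiple of $[\bar\lambda_1]\in H^1(\tilde X,\mathcal O_{\tilde X})$. It follows that $\Omega\wedge\bar\lambda_1$ is $\bar\partial$-exact. Wedging with $\bar\lambda_2\wedge\dots\wedge\bar\lambda_d$ and integrating, we get $\int_{\tilde X}\Omega\wedge\bar\Omega=0$. This contradicts $\Omega\ne0$. ∎

## §3. Singularities of Theta Divisors

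We begin with a consequence of Theorem 4 for symmetric subschemes, and then deduce the results stated in the Introduction.

*Symmetric Subschemes*

Let $(A,\Theta)$ be an indecomposable p.p.a.v. of dimension $g\ge3$. Consider the following condition on an ideal sheaf $\mathcal I\subset\mathcal O_A$:
$$H^i\big(A,\mathcal I(2\Theta)\otimes P\big)=0\quad\text{for all }i>0\text{ and all }P\in\operatorname{Pic}^0(A). \tag{$*$}$$
We use three known results.

**Theorem 3.1.**

(3.1.1) ([MP1, Theorem 28.2]). *The Hodge ideal $I_1(\Theta)$ satisfies $(*)$.*

(3.1.2) ([MeP]; see also [HJ]). *Let $Z\subsetneq A$ be a nonempty closed subscheme whose ideal satisfies $(*)$. Then $Z$ is integral, and there is a subvariety $V$ of dimension $g-1-\dim Z$ such that $Z-V=\Theta$.*

(3.1.3) ([MeP], [HJ], using [Ch]). *If $\dim\operatorname{Sing}\Theta=g-3$, then $(A,\Theta)$ is a hyperelliptic Jacobian.*

**Proposition 3.2.** *Assume that $(A,\Theta)$ is not a hyperelliptic Jacobian. Let $Z\subset A$ be a nonempty closed subscheme of codimension at least two, with $Z=-Z$, whose ideal satisfies $(*)$. Then $Z$ is a single reduced two-torsion point.*

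*Proof.* By (3.1.2), $Z$ is integral and $Z-V=\Theta$, where $\dim V=g-1-\dim Z\ge1$. Since $Z$ and $\Theta$ are symmetric, we also have $Z+V=\Theta$.

Suppose that $\dim Z>0$. Then $\dim\operatorname{Sing}\Theta\ge g-3$ by Theorem 4, and equality holds because $\Theta$ is normal [EL]. This is excluded by (3.1.3). So $Z$ is a reduced point, and it is fixed by $-1$. ∎

*Theta Divisors*

*Proof of Theorem 1.* Let $Z$ be the scheme defined by $I_1(\Theta)$. By (1.1.2), its points are exactly those at which $\tilde\alpha_p(\Theta)<2$. It is symmetric, it is supported in $\operatorname{Sing}\Theta$, and its ideal satisfies $(*)$ by (3.1.1).

If $Z$ is nonempty, Proposition 3.2 shows that $I_1(\Theta)=\mathfrak m_{p_0}$ for a two-torsion point $p_0$. As $\Theta$ has rational singularities [EL], Theorem 3 gives the inequality at $p_0$ together with the case of equality. ∎

*Proof of Corollary 2.* If $(A,\Theta)$ is a product, then $\Theta$ is not normal but the pair is log canonical, so $\tilde\alpha(\Theta)=1$. The value $3/2$ for hyperelliptic Jacobians is computed in [SY]. Thus (i) follows from Theorem 1.

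For (ii), let $S$ be a component of $\Sigma_k(\Theta)$ of codimension $c<2k$. By (1.1.3), $\tilde\alpha_p(\Theta)\le c/k<2$ along $S$. Hence $S=\{p_0\}$ and $c=g$. Then $g/k\ge2g/(g+1)$, so $2k-1\le g<2k$. ∎

**Example 3.3.** An exceptional point need not have multiplicity $(g+1)/2$. Let $C$ be a non-hyperelliptic curve of genus four whose canonical model lies on a quadric cone. The theta divisor of its Jacobian has a single singular point, a double point of rank three. This is an $A_k$ singularity with $k\ge2$, and its minimal exponent is $\frac32+\frac1{k+1}<2$.

We close with the counterpart of Theorem 1 for pluri-theta divisors, which sharpens [EL, Proposition 3.5] in the symmetric case.

**Proposition 3.4.** *Let $(A,\Theta)$ be as in Theorem 1. Let $D\equiv\Theta$ be a symmetric effective $\mathbf Q$-divisor whose support contains no translate of $\Theta$. Then $(A,2D)$ is log canonical away from at most one point, and $\big(A,\frac{2g}{g+1}D\big)$ is log canonical everywhere.*

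*Proof.* For rational $0<c<2$, the multiplier ideal $\mathcal J(cD)$ satisfies $(*)$ by Nadel vanishing. By (3.1.2), a divisor in its zero scheme would be a translate of $\Theta$, which is excluded. So by Proposition 3.2, $\mathcal J(cD)$ is either trivial or the ideal of a point.

These ideals decrease with $c$. Hence there is a point $p$ such that $\mathfrak m_p\subseteq\mathcal J(cD)$ for all $c<2$, which proves the first assertion. For any divisor $G$ over $A$, with log discrepancy $a_G$, this inclusion and (1.6) give
$$2\operatorname{ord}_GD\ \le\ a_G+\operatorname{ord}_G\mathfrak m_p\ \le\ \Big(1+\frac1g\Big)a_G.$$
This proves the second. ∎
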